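\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cZ}{\mathcal{Z}}
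\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\uK}{\underline{K}}

\title{Homomorphisms into $\cZ$-stable and pure $C^*$-algebras\\
with non-linear quasitraces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unital monomorphisms from a separable nuclear $C^*$-algebra satisfying the UCT
into an arbitrary unital simple stably finite $\cZ$-stable $C^*$-algebra
are classified up to approximate unitary equivalence,
and the range of the invariant is determined.
The target need not be exact, and its quasitraces need not be traces.
The invariant consists of the $KL$-class, the induced map on quasitraces,
and an extension of the de la Harpe--Skandalis determinant to quasitraces.
An example shows that this extension is needed.
For AH domains, and more generally for domains of
locally finite nuclear dimension, the target is only required to be pure.
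\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\phi,\psi:C\to A$ be unital monomorphisms between $C^*$-algebras.
We look for invariants which decide whether there are unitaries $u_n\in A$
with $u_n\phi(c)u_n^*\to\psi(c)$ for all $c\in C$.
H. Matui \cite[Theorem 6.6, Corollary 6.8, Theorem 7.1]{M} proved that
$KL$, traces and a determinant $\Theta_{\phi,\psi}$ suffice
for two classes of separable simple $\cZ$-stable targets:
those which have tracial rank zero after tensoring with a UHF algebra,
and the exact ones with finitely many extremal traces
whose projections separate traces.
His domains are AH algebras and certain simple nuclear algebras.
Here we treat every unital simple stably finite $\cZ$-stable target
and every unital separable nuclear domain satisfying the UCT,
as well as many targets which are not $\cZ$-stable
(Theorem \ref{main}, Corollary \ref{simple}, Theorem \ref{range}).

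Matui's theorem has been extended several times.
H. Lin and Z. Niu \cite{LN} allowed targets of rational tracial rank one,
and G. Gong, Lin and Niu \cite{GLN} dealt with maps between
classifiable simple algebras.
Building on the work of C. Schafhauser \cite{Sch},
J. Carri\'on, J. Gabe, Schafhauser, A. Tikuisis and S. White \cite{CGSTW}
classified the unital embeddings of separable nuclear UCT algebras
into simple $\cZ$-stable algebras with strict comparison by traces.
More recently $\cZ$-stability has been removed for some monotracial targets.
S. Hua and White \cite{HW} did so for $\mathrm{II}_1$ factors.
G. A. Elliott, C. G. Li and Niu \cite{ELN} did so for simple exact algebras
with stable rank one and strict comparison,
using G. Szab\'o's uniqueness theorem for $KK$-theory \cite{Sz}.
Some regularity of the target is indispensable \cite{Pag}.

In each of these classification results,
the quasitraces of the target are traces.
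(L. Robert's classification by the Cuntz semigroup \cite{Rob}
has no such restriction, but its domains have trivial $K_1$.)
Quasitraces are traces on exact algebras \cite{H},
but a recent preprint of OpenAI \cite{OAI} shows that this fails in general.
The restriction then affects the invariant itself.
We exhibit a simple $\cZ$-stable algebra $A$ and
a continuum of inequivalent monomorphisms $C(\T)\to A$
which agree on $KL$, on all quasitraces and on the tracial determinant
(Proposition \ref{example}).
What is missing is a determinant for non-linear quasitraces.
The construction of P. de la Harpe and G. Skandalis \cite{HS}
depends on linearity, so we give a different one, based on Bott periodicity.
It yields a homomorphism
$\Theta_{\phi,\psi}:K_1(C)\to\Aff(QT(A))/\Ima D_A$,
where $QT(A)$ is the space of normalized quasitraces
and $D_A$ is its pairing with $K_0(A)$.

Our targets form the class $\cP$ of unital pure $C^*$-algebras
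each of whose non-zero quotients has a normalized quasitrace.
Let $A\in\cP$, let $C$ be a unital separable nuclear UCT algebra,
and assume one of the following.
\begin{itemize}
\item[(a)] $A$ or $C$ is $\cZ$-stable.
\item[(b)] $QT(A)$ has finitely many extreme points.
\item[(c)] $C$ has tracially locally finite nuclear dimension
(for instance, $C$ is commutative, AH or ASH).
\end{itemize}
We prove that unital full homomorphisms $\phi,\psi:C\to A$ are
approximately unitarily equivalent exactly when
\[
KL(\phi)=KL(\psi),\qquad
\tau\circ\phi=\tau\circ\psi\quad\forall\tau\in QT(A),\qquad
\Ima\Theta_{\phi,\psi}\subset\overline{\Ima D_A}/\Ima D_A.
\]
The accompanying existence theorem needs none of (a), (b), (c).
We have not been able to decide whether they can also be dropped
from the uniqueness theorem; see Remark \ref{open}.

Our overall scheme is the trace-kernel method of \cite{Sch,CGSTW}.
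Section 2 lists the results that we quote.
Section 3 constructs the determinant.
In Section 4 we study the quotient $M$ of the sequence algebra of $A$
by the sequences which are small in all quasitraces.
In Section 5 we classify homomorphisms into $M$.
Arguments which need linearity are carried out in the domain,
where Haagerup's theorem is available.
Section 6 classifies the lifts of these homomorphisms,
and Section 7 contains the main theorems and the example.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Notations}
We write $\cZ$ for the Jiang--Su algebra, $\K$ for the compact operators,
and $Q$ for the universal UHF algebra, with trace $\tr$.
Fix a positive contraction $\ell\in Q$
whose spectral distribution is Lebesgue measure on $[0,1]$.
The hereditary subalgebra generated by $b\geq0$ is $\her(b)$.
A homomorphism is \emph{full} if the image of each non-zero element
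generates the target as an ideal.
For a simple target this just means injective.
Order zero maps are completely positive and contractive.
Such a map $\theta$ on a unital algebra has the form $\theta(1)\pi(\cdot)$,
where $\pi$ is a homomorphism into the bidual commuting with $\theta(1)$
\cite{WZ1}.

\subsection{Quasitraces}
A quasitrace always means a bounded $2$-quasitrace.
We refer to \cite{BH,H} for the following facts.
Let $B$ be unital.
A quasitrace $\tau$ on $B$ is order preserving, norm continuous,
linear on commutative subalgebras, and satisfies $\tau(x^*x)=\tau(xx^*)$.
We use the same letter for its unnormalized extension to $M_n(B)$.
The normalized quasitraces form a compact convex set $QT(B)$.
A self-adjoint $a\in M_n(B)$ gives $\hat a\in\Aff(QT(B))$
by $\hat a(\tau)=\tau(a)$,
and $D_B:K_0(B)\to\Aff(QT(B))$ is defined by $D_B([p])=\hat p$.
For normal $a$, let $\mu_{\tau,a}$ be its spectral measure under $\tau$.
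The rank $d_\tau(x)=\lim_k\tau((x^*x)^{1/k})$ is
lower semicontinuous and subadditive in $x$,
satisfies $d_\tau(yxz)\leq d_\tau(x)$,
and respects Cuntz subequivalence $\precsim$.

By Haagerup's theorem \cite[Theorem 5.11]{H},
$QT(C)$ is the tracial state space $T(C)$ if $C$ is unital and nuclear.
In particular the normalized quasitraces of $C\otimes Q$ are
the traces $\rho\otimes\tr$ with $\rho\in T(C)$.

Put $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$ and
$\|x\|_2=\sup_{\tau\in QT(B)}\|x\|_{2,\tau}$.
By \cite[Lemma 3.5]{H},
\[
\|x+y\|_{2,\tau}^{2/3}\leq\|x\|_{2,\tau}^{2/3}+\|y\|_{2,\tau}^{2/3},\qquad
\|yxz\|_{2,\tau}\leq\|y\|\,\|x\|_{2,\tau}\|z\|.
\]
Hence on bounded sets the algebraic operations,
continuous functional calculus and $\tau$ itself are
uniformly $\|\cdot\|_{2,\tau}$-continuous, with moduli independent of $\tau$.
The kernel $\{x\mid\|x\|_{2,\tau}=0\}$ is a closed ideal,
and $\tau$ descends to the quotient.

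\begin{rem}\label{Borel}
Suppose that $X\subset QT(B)$ is compact and that
$\sup_{\sigma\in X}\|x-y\|_{2,\sigma}^{2/3}$ is
a complete metric on the unit ball of $B$.
Let $a\in B$ be normal and let $S$ be a closed set
with $\mu_{\sigma,a}(S)=0$ for all $\sigma\in X$.
By Dini's theorem, the measure of the $1/j$-neighborhood of $S$
tends to $0$ uniformly on $X$.
Choose continuous functions $0\leq g_j\leq1$ which vanish near $S$
and equal $1$ outside this neighborhood.
Then $f(a)=\lim_j(fg_j)(a)$ extends the functional calculus
to a homomorphism on the bounded functions which are continuous off $S$.
\end{rem}

Following \cite{V}, we say that a unital nuclear algebra $C$ has
\emph{tracially locally finite nuclear dimension} if
any finitely many contractions in $C$ can be approximated in $\|\cdot\|_2$
by contractions in a subalgebra of finite nuclear dimension \cite{WZ2}.

\subsection{The entire $K$-group and Cuntz pairs}
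Let $\uK(B)$ be the direct sum of the groups $K_i(B)$ and $K_i(B;\Z_n)$.
We write $\Hom_\Lambda$ for the graded homomorphisms
commuting with the coefficient and Bockstein operations.
Let $C$ be separable and nuclear.
For non-separable $B$, the group $KK(C,B)$ is
the inductive limit over the separable subalgebras of $B$.
If $C$ satisfies the UCT, then
$KK(C,B)\to\Hom_\Lambda(\uK(C),\uK(B))$ is surjective \cite{DL},
and we identify its range with $KL(C,B)$.

Two homomorphisms $\phi,\psi:C\to E$ which agree modulo an ideal $I$
define a class $[\psi,\phi]\in KK(C,I)$, natural in the pair $(E,I)$.
Its image in $KK(C,E)$ is $[\psi]-[\phi]$,
and it does not change when $\psi$ is conjugated by a unitary in $1+I$.
For unital maps it sends $[u]\in K_1(C)$ to $[\psi(u)\phi(u)^*]\in K_1(I)$.
See \cite[Section 5]{CGSTW}.

Call a homomorphism from $C$ to a unital algebra \emph{large}
if its unital extension to the forced unitization of $C$ is full.

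\begin{thm}\label{KK}
Let $C$ be separable and nuclear, and
let $I$ be separable and stable with almost unperforated Cuntz semigroup.
\begin{enumerate}
\item A large homomorphism $C\to\cM(I)/I$ with trivial class in $\Ext(C,I)$
lifts to a homomorphism $C\to\cM(I)$.
\item If $\phi:C\to\cM(I)$ is large, then every element of $KK(C,I)$
equals $[\psi,\phi]$ for some large $\psi:C\to\cM(I)$.
\item If $\phi,\psi:C\to\cM(I)$ are large, agree modulo $I$
and satisfy $[\psi,\phi]=0$, then there are unitaries $u_n\in1+I$
with $\|u_n\phi(c)u_n^*-\psi(c)\|\to0$ for all $c\in C$.
\item If $C$ satisfies the UCT, then in (3) it is enough that
$[\psi,\phi]$ vanishes in $KL(C,I)$.
\end{enumerate}
\end{thm}
\begin{proof}
The algebra $I$ has the corona factorization property \cite{OPR}.
So a homomorphism from $C$ to $\cM(I)$ or $\cM(I)/I$ is large
exactly when it is absorbing (\cite{EK,G16}; see \cite[Section 5]{CGSTW}).
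This gives (1).
Statement (2) is the $KK$-existence theorem of \cite[Section 5]{CGSTW},
and (3) is \cite[Theorem A]{Sz}.

Statement (4) is a known consequence, and we recall the argument.
The algebra $\tilde I=C(\N\cup\{\infty\},I)$ is
an inductive limit of finite direct sums of copies of $I$,
so it satisfies the hypotheses.
By \cite[Theorems 3.5 and 4.1]{D} there is $y\in KK(C,\tilde I)$
whose value is $0$ at each $n\in\N$ and $[\psi,\phi]$ at $\infty$.
Regard $\phi$ as a constant map into $\cM(\tilde I)$,
and write $y=[\chi,\phi]$ by (2).
The evaluations $\chi_n$ and $\chi_\infty$ are large,
$\chi_n\to\chi_\infty$ pointwise in norm,
and $[\chi_n,\phi]=0=[\chi_\infty,\psi]$.
Apply (3) to these pairs.
\end{proof}

\subsection{The target algebras}
A $C^*$-algebra $A$ is \emph{pure} \cite{W,APTV} if
its Cuntz semigroup $\Cu(A)$ is almost unperforated and almost divisible.
The first condition says that $(m+1)x\leq my$ implies $x\leq y$.
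The second says that for $x'\ll x$ and $m\in\N$
there is $y$ with $my\leq x$ and $x'\leq(m+1)y$.

\begin{df}
Let $\cP$ be the class of non-zero unital pure $C^*$-algebras
each of whose non-zero quotients has a normalized quasitrace.
\end{df}

The class $\cP$ is closed under taking matrix algebras.
It contains all unital simple stably finite pure algebras \cite{BH},
and $\cZ$-stable algebras are pure \cite{R04,W}.

Let $A\in\cP$ and $a,b\in(A\otimes\K)_+$.
If $d_\tau(b)>0$ for all $\tau\in QT(A)$, then $b$ is full.
Every functional on $\Cu(A)$ taking the value $1$ at $[b]$
is then a multiple of some $d_\tau$.
Thus \cite[Propositions 4.2 and 6.2]{ERS} gives
\begin{equation}\label{comp}
d_\tau(a)<d_\tau(b)\quad\forall\tau\in QT(A)
\quad\Longrightarrow\quad a\precsim b.
\end{equation}
We combine this with \cite[Proposition 2.4]{R92}:
if $a\precsim b$ and $\ep>0$, then there is $x$ with
$x^*x=(a-\ep)_+$ and $xx^*\in\her(b)$.

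%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Determinants associated with quasitraces}

The aim of this section is to define $\Theta_{\phi,\psi}$
without using linearity.

A \emph{path} over a unital $C^*$-algebra $B$ is
a continuous map $\xi:[0,1]\to U(M_n(B))$.
We write $\bar\xi$ for the reversed path and
$\xi*\eta$ for $\xi$ followed by $\eta$.
For self-adjoint $a$ let $e_a(t)=\exp(2\pi ita)$,
and call $a$ a \emph{logarithm} of $e_a(1)$.
If $\xi$ is a loop, then Bott periodicity assigns
to $t\mapsto\xi(t)\xi(0)^*$ a class $[\xi]\in K_0(B)$.
It is invariant under free homotopy,
and we normalize it by $[e_p]=[p]$ for projections $p$.

\begin{lem}\label{det}
To every path $\xi$ over a unital $C^*$-algebra $B$
one can assign $\Delta_B(\xi)\in\Aff(QT(B))$ so that the following hold.
\begin{enumerate}
\item $\Delta_{B'}(\pi\circ\xi)(\tau)=\Delta_B(\xi)(\tau\circ\pi)$
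for every unital homomorphism $\pi:B\to B'$ and $\tau\in QT(B')$.
\item $\Delta_B$ is invariant under homotopies fixing the endpoints,
and is additive under concatenation and direct sums.
\item $\Delta_B(\xi)=D_B([\xi])$ for loops, and $\Delta_B(e_a)=\hat a$.
\item $\Delta_B$ vanishes on $t\mapsto w(t)uw(t)^*$
for every path $w$ and unitary $u$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\tau\in QT(B)$.
If $\xi(0)$ and $\xi(1)$ have logarithms $a$ and $b$, consider the number
\begin{equation}\label{formula}
D_B([e_a*\xi*\bar e_b])(\tau)-\tau(a)+\tau(b).
\end{equation}
It is unchanged by unital homomorphisms which preserve the quasitrace.

Fix a free ultrafilter $\omega$.
Let $B_\tau$ be the quotient of $\ell^\infty(B)$ by the kernel of
the quasitrace $(x_k)_k\mapsto\lim_\omega\tau(x_k)$,
and call the induced quasitrace $\tau$ again.
Given $u\in U(M_n(B))$, choose $z\in\T$ with $\mu_{\tau,u}(\{z\})=0$.
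Choose uniformly bounded continuous real functions $f_k$ on $\T$ such that
$\exp(2\pi if_k(\zeta))=\zeta$ when $|\zeta-z|\geq1/k$.
Then $c=(f_k(u))_k$ is a logarithm of $u$ in $M_n(B_\tau)$,
and it commutes with everything in $M_n(B)$ that commutes with $u$.
We can arrange $\|c\|\leq1$.

We claim that \eqref{formula} does not depend on $a$ and $b$.
Take $c$ as above for $u=\xi(0)$, and work in $B_\tau$.
Since $a$ and $c$ commute, $a-c=\sum_kkp_k$
for finitely many orthogonal projections $p_k$, $k\in\Z$.
The path $e_a=e_{a-c}e_c$ is homotopic to $e_{a-c}*e_c$, and
\[
[e_{a-c}]=\sum_kk[p_k],\qquad\tau(a)=\tau(c)+\sum_kk\tau(p_k).
\]
The second equality uses linearity only on a commutative subalgebra.
So replacing $a$ by $c$ does not change \eqref{formula}.
The same argument applies to $b$, and the claim follows.

Define $\Delta_B(\xi)(\tau)$ by computing \eqref{formula} in $B_\tau$.
This is well defined by the claim applied to $B_\tau$.
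A unital homomorphism $\pi:B\to B'$ induces
a quasitrace preserving homomorphism $B_{\tau\circ\pi}\to B'_\tau$,
which proves (1).
Statements (2) and (3) are immediate from \eqref{formula}.
For (4), take a logarithm $c$ of $u$ and
put $a=w(0)cw(0)^*$ and $b=w(1)cw(1)^*$.
Then $\tau(a)=\tau(b)$, and the loop in \eqref{formula} is
the boundary of the square $(s,t)\mapsto w(t)e_c(s)w(t)^*$.

It remains to show that $\Delta_B(\xi)$ is continuous and affine.
The endpoints of $\xi$ have logarithms over $B'=\prod_{\tau}B_\tau$.
By (1) and \eqref{formula},
the composition of $\Delta_B(\xi)$ with $QT(B')\to QT(B)$
is continuous and affine.
This map is a continuous affine surjection of compact Hausdorff convex sets,
so $\Delta_B(\xi)$ has the same two properties.
\end{proof}

\begin{lem}\label{Theta}
Let $\phi,\psi:C\to B$ be unital homomorphisms with $K_1(\phi)=K_1(\psi)$
and $\tau\circ\phi=\tau\circ\psi$ for all $\tau\in QT(B)$.
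There is a homomorphism
\[
\Theta_{\phi,\psi}:K_1(C)\to\Aff(QT(B))/\Ima D_B
\]
such that $\Theta_{\phi,\psi}([u])=\Delta_B(\xi)+\Ima D_B$
whenever $\xi$ is a path from $\phi(u)$ to $\psi(u)$.
Moreover $\Theta_{\phi,\chi}=\Theta_{\phi,\psi}+\Theta_{\psi,\chi}$
for a third such map $\chi$,
and $\Theta_{\phi,\Ad w\circ\phi}=0$ for $w\in U(B)$.
\end{lem}
\begin{proof}
A path $\xi$ exists after replacing $u$ by some $u\oplus1_k$,
and two choices differ by a loop.
If $\zeta$ is a path from $u$ to $v$, then
$(\phi\circ\bar\zeta)*\xi*(\psi\circ\zeta)$ joins $\phi(v)$ to $\psi(v)$.
It has the same determinant as $\xi$, by Lemma \ref{det} (1) and (2).
So $\Theta_{\phi,\psi}$ is well defined.
Direct sums show that it is additive,
and concatenation gives the formula for $\Theta_{\phi,\chi}$.
For the last assertion, conjugate $\phi(u)\oplus1_n$
by a path from $1$ to $(w\otimes1_n)\oplus(w^*\otimes1_n)$,
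and use Lemma \ref{det} (4).
\end{proof}

We write $\bar\Theta_{\phi,\psi}$ for the induced map
into $\Aff(QT(B))/\overline{\Ima D_B}$.

\begin{rem}
If $\tau$ is a trace, then \eqref{formula} shows that
$\Delta_B(\xi)(\tau)$ is the determinant of \cite{HS}.
So $\Theta_{\phi,\psi}$ is the invariant of \cite[Lemma 3.1]{M}
when $QT(B)=T(B)$.
We do not claim that $\Delta_B$ is additive under pointwise products.
This is why we use a path from $\phi(u)$ to $\psi(u)$
instead of the unitary $\phi(u)^*\psi(u)$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A quotient of real rank zero}

In Sections 4--6 we fix $A\in\cP$.
This section describes the projections and unitaries of
the quotient $M$ defined below.
See \cite{EHSSTW} for results of this kind in the presence of traces,
and \cite{L} for the simple case.

Let $A_\infty=\ell^\infty(A)/c_0(A)$, and consider
\[
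J=\{(x_n)_n\in A_\infty\mid\|x_n\|_2\to0\},\qquad
q:A_\infty\to M=A_\infty/J.
\]
A sequence $(\tau_n)_n$ in $QT(A)$ and a free ultrafilter $\omega$ give
a \emph{limit quasitrace} $\sigma((x_n)_n)=\lim_\omega\tau_n(x_n)$
on $A_\infty$ and on $M$.
Let $X\subset QT(M)$ be the closure of the set of limit quasitraces.
On $M$ we use the notation
\[
\|x\|_2=\sup_{\sigma\in X}\|x\|_{2,\sigma}=\limsup_n\|x_n\|_2.
\]
Let $V$ be the space of bounded sequences in $\Aff(QT(A))$
modulo null sequences.
It contains $\Aff(QT(A))$ as the constant sequences.
An element $(f_n)_n$ is determined by its values $\lim_\omega f_n(\tau_n)$,
and we order $V$ by these values.
For a self-adjoint matrix $a=(a_n)_n$ over $A_\infty$ or $M$,
we now write $\hat a=(\hat a_n)_n\in V$.

We often use the standard \emph{diagonal argument}, in the following form.
Impose countably many conditions on countably many contractions
in a matrix algebra over $M$.
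Each condition says that a $*$-polynomial with coefficients in that algebra
vanishes, or is an equality or inequality in $V$
involving $\hat a$ for such a polynomial $a$.
If any finitely many conditions can be met up to any tolerance,
measured by $\|\cdot\|_2$ and the norm of $V$,
then all of them can be met exactly.
To see this, use the $k$-th approximate solution in the coordinates
$n_k\leq n<n_{k+1}$, where $n_k$ grows fast enough.
In particular the unit ball of $M$ is complete,
so Remark \ref{Borel} applies.
The same argument works in $A_\infty$ with the operator norm.

\begin{lem}\label{compM}
Let $p\in M_k(M)$ be a projection and let $b,c\in M_k(M)$ be
positive contractions with $cb=b$ and $\hat p\leq\hat b$.
Then there is $v\in M_k(M)$ with $v^*v=p$ and $cv=v$.
\end{lem}
\begin{proof}
Lift $p,b,c$ to sequences of positive contractions with $c_nb_n=b_n$.
This is possible because $b$ and $1-c$ are orthogonal.
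Fix $m\in\N$, and choose $z\in(A\otimes\K)_+$ with $m[z]\leq[1]\leq(m+1)[z]$.
For large $n$ and all $\tau\in QT(A)$,
\[
d_\tau((p_n-\tfrac12)_+)\leq\tau(\min(2p_n,1))
<\tau(b_n)+\tfrac1{m+1}\leq d_\tau(b_n\oplus z).
\]
By \eqref{comp} there is $y_n$ with $y_n^*y_n=3(p_n-\frac23)_+$
and $y_ny_n^*\in\her(b_n\oplus z)$.
Put $v_n=(1_k\oplus0)y_n\in M_k(A)$.
Then $c_nv_n=v_n$, and $y_n^*y_n-v_n^*v_n$ is
a positive contraction which is Cuntz below $z$.
So $v=(v_n)_n$ satisfies $cv=v$ and $\|p-v^*v\|_2^2\leq1/m$.
The diagonal argument finishes the proof.
\end{proof}

\begin{lem}\label{proj}
\begin{enumerate}
\item If $p,p'$ are projections over $M$ with $\hat p\leq\hat p'$,
then $p$ is equivalent to a subprojection of $p'$.
If $\hat p=\hat p'$, then $p$ and $p'$ are equivalent.
\item Every $f\in V$ with $0\leq f\leq1$ equals $\hat p$
for a projection $p\in M$.
\item Every finite dimensional subalgebra of $M$
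commutes with a unital copy of $Q$ in $M$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Apply Lemma \ref{compM} with $b=c=p'$.
If $\hat p=\hat p'$, then $\|p'-vv^*\|_2=0$.

(2) We first find a projection over $M$ realizing $\hat h$,
where $h\in M_k(A)_+$.
Fix an integer $l>k\|h\|$.
For $m\in\N$ put $x_s=\sum_{j\geq s}[(h-j/m)_+]$ in $\Cu(A)$.
Then $x_3\ll x_2\ll x_1$, and
\[
m\tau(h)-3k\leq d_\tau(x_3),\qquad d_\tau(x_1)\leq m\tau(h).
\]
Choose $b$ with $m[b]\leq x_1$ and $x_2\leq(m+1)[b]$.
Then choose $\delta>0$ with $x_3\leq(m+1)[(b-2\delta)_+]$.
By \eqref{comp} we have $b\precsim1_l$,
so there is $x$ with $x^*x=(b-\delta)_+$ and $xx^*\in M_l(A)$.
The element $e=\min(xx^*/\delta,1)$ satisfies
\[
\frac{m\tau(h)-3k}{m+1}\leq d_\tau((b-2\delta)_+)
\leq\tau(e^2)\leq\tau(e)\leq d_\tau(b)\leq\tau(h)
\]
for all $\tau$.
As $m\to\infty$ these elements define
a projection $p_h\in M_l(M)$ with $\hat p_h=\hat h$.

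The functions $g=\hat h-\hat h'$ form a subspace of $\Aff(QT(A))$,
because we may take direct sums.
It contains the constants and separates points, so it is dense.
If such a function satisfies $0\leq g\leq1$, then two applications of (1)
give a projection in $M$ realizing $g$.
Now represent $f$ by a sequence $(g_n)_n$ of such functions.
A sufficiently late coordinate of the projection realizing $g_n$ is
a positive contraction $e_n\in A$ with
$\|\hat e_n-g_n\|<1/n$ and $\|e_n-e_n^2\|_2<1/n$.
Take $p=(e_n)_n$.

(3) By (1) and (2), every projection of $M$ is
a sum of $n$ equivalent projections, for any $n$.
So every non-zero projection is the unit of a copy of $Q$.
We may assume that the given subalgebra is unital.
In each simple summand, with matrix units $e_{ij}$,
take a copy of $Q$ with unit $e_{11}$ and
apply $y\mapsto\sum_ie_{i1}ye_{1i}$.
Then add over the summands.
\end{proof}

\begin{lem}\label{rr0}
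The algebra $M$ has real rank zero, its unitary group is connected,
and $K_1(M)=0$.
\end{lem}
\begin{proof}
Let $u\in U(M)$ and $0<\ep<1$.
We construct a unitary $w$ with $\|w-u\|\leq4\ep$ and
$\mu_{\sigma,w}(\{1\})=0$ for all $\sigma\in X$.
Put $\ep_n=2^{-n}\ep$ and choose $\lambda_n\in\T$ with $|\lambda_n-1|=\ep_n$.
Start with $u_0=u$.
Suppose that we have a unitary $u_{n-1}$ and orthogonal projections
$p_1,\dots,p_{n-1}$ with $u_{n-1}p_k=\lambda_kp_k$ for $k<n$.

Choose continuous $f,g:\T\to[0,1]$ with $f(1)=1$, $gf=f$
and $g(z)=0$ for $|z-1|\geq\ep_n$.
Lemmas \ref{compM} and \ref{proj} give a projection $p_n$ such that
$g(u_{n-1})p_n=p_n$ and $\sigma(p_n)=\sigma(f(u_{n-1}))$ for $\sigma\in X$.
It is orthogonal to $p_1,\dots,p_{n-1}$.
Both $(u_{n-1}-1)p_n$ and $p_n(u_{n-1}-1)$ have norm at most $\ep_n$.
Let
\[
x=\lambda_np_n+(1-p_n)u_{n-1}(1-p_n).
\]
Then
\begin{align*}
u_{n-1}-x&=p_n(u_{n-1}-\lambda_n)+(1-p_n)u_{n-1}p_n,\\
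1-x^*x&=(1-p_n)u_{n-1}^*p_nu_{n-1}(1-p_n),
\end{align*}
and there is a similar formula for $1-xx^*$.
So $x$ is invertible.
Since $0\leq1-|x|\leq1-x^*x$, the unitary $u_n=x|x|^{-1}$ satisfies
\[
\|u_n-u_{n-1}\|\leq4\ep_n,\qquad d_\sigma(u_n-u_{n-1})\leq3\sigma(p_n).
\]
Also $u_np_k=\lambda_kp_k$ for $k\leq n$, so the induction continues.

Let $w=\lim u_n$.
For $\sigma\in X$ we have $d_\sigma(1-u_{n-1})\geq1-\sigma(p_n)$.
By subadditivity and lower semicontinuity of the rank,
\[
d_\sigma(1-w)\geq d_\sigma(1-u_{n-1})-d_\sigma(w-u_{n-1})
\geq1-4\sum_{k\geq n}\sigma(p_k).
\]
The $p_k$ are orthogonal, so the right-hand side tends to $1$.
Hence $\mu_{\sigma,w}(\{1\})=0$.

By Remark \ref{Borel}, $w$ has a logarithm in $M$.
Thus $U(M)$ is connected.
The same holds with $M_k(A)$ in place of $A$, so $K_1(M)=0$.
Finally, let $a$ be a self-adjoint contraction and take $u=e^{ia}$.
For small $\ep$ we get $w=e^{ib}$, where $b$ is close to $a$ and
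$\mu_{\sigma,b}(\{0\})=0$ for all $\sigma\in X$.
Then $\operatorname{sign}(b)$ exists in $M$,
and $b+\ep\operatorname{sign}(b)$ is self-adjoint and invertible.
So $M$ has real rank zero.
\end{proof}

By Lemma \ref{proj}, the map $[p]\mapsto\hat p$ identifies $K_0(M)$ with $V$.
We therefore have an exact sequence
\begin{equation}\label{exact}
0\to K_0(J)\to K_0(A_\infty)\to V\xrightarrow{\ \partial\ }
K_1(J)\to K_1(A_\infty)\to0.
\end{equation}
Here $\partial$ lifts a loop based at $1$ to a path starting at $1$
and takes its endpoint.
As $V$ is uniquely divisible, $K_*(M;\Z_n)=0$, and so
\begin{equation}\label{coeff}
K_*(J;\Z_n)\cong K_*(A_\infty;\Z_n).
\end{equation}
Let $V_0$ be the image of $K_0(A_\infty)$ in $V$, and
put $G=\Aff(QT(A))/\overline{\Ima D_A}$.

\begin{lem}\label{V0}
The group $V_0$ consists of the classes of bounded sequences in $\Ima D_A$.
Consequently the constant sequences give an embedding $G\subset V/V_0$.
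\end{lem}
\begin{proof}
Projections over $A_\infty$ lift to sequences of projections,
which gives one inclusion.
For the other, let $x=[p]-[p']\in K_0(A)$ satisfy $\|D_A(x)\|<k$.
By \eqref{comp}, $p'$ is equivalent to a subprojection of $p\oplus1_k$.
By \eqref{comp} again, the complement is
equivalent to a projection in $M_{2k}(A)$.
So $x+k[1]$ is represented in a matrix size which depends only on $k$.
\end{proof}

A path $\xi$ over $A_\infty$ lifts to a path $(\xi_n)_n$ over $\ell^\infty(A)$.
Put $\Delta_\infty(\xi)=(\Delta_A(\xi_n))_n$.
Lemma \ref{det}, applied to $\ell^\infty(A)$,
shows that this sequence is bounded,
and that its value at a limit quasitrace $\sigma$ is
\begin{equation}\label{limit}
\Delta_{A_\infty}(\xi)(\sigma)=\Delta_M(q\circ\xi)(\sigma).
\end{equation}
Thus $\Delta_\infty(\xi)\in V$ is well defined.
Suppose that unital homomorphisms $\Phi,\Psi:C\to A_\infty$
agree on $K_1$ and on limit quasitraces.
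The proof of Lemma \ref{Theta}, with $\Delta_\infty$ in place of $\Delta_B$,
gives a homomorphism
\[
\Theta^\infty_{\Phi,\Psi}:K_1(C)\to V/V_0
\]
with the same properties.
For maps into $A$, Lemma \ref{V0} identifies
$\Theta^\infty_{\phi,\psi}$ with $\bar\Theta_{\phi,\psi}$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{McDuff homomorphisms}

Throughout this section $C$ is unital, separable and nuclear.
We single out a class of homomorphisms $C\to M$ and classify it by traces.

\begin{df}
A unital homomorphism $\alpha:C\to M$ is \emph{McDuff}
if $\alpha(C)$ commutes with a unital copy of $Q$ in $M$.
A unital homomorphism into $A_\infty$ or $A$ is McDuff
if its composition with $q$ is.
\end{df}

Connes' theorem \cite{C} and the Kaplansky density theorem for
order zero maps \cite[Lemma 1.1]{HKW} have the following consequence.
Given $\rho\in T(C)$, a finite set $F\subset C$ of contractions and $\ep>0$,
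there are a finite dimensional algebra $E$,
an order zero map $\theta:E\to C$ and contractions $x_c\in E$ such that
\begin{equation}\label{hyp}
\sum_{c\in F}\|c-\theta(x_c)\|_{2,\rho}^2<\ep.
\end{equation}

\begin{lem}\label{oz}
If $E$ is finite dimensional and $\theta:E\to M$ has order zero,
then $\theta(E)$ commutes with a unital copy of $Q$ in $M$.
\end{lem}
\begin{proof}
Write $\theta=\theta(1)\pi(\cdot)$.
For each summand of $E$, with matrix units $e_{ij}$,
use Lemma \ref{rr0} to approximate $\theta(e_{11})$ in norm by
a positive $b\in\her(\theta(e_{11}))$ with finite spectrum.
The elements $\pi(e_{i1})b\pi(e_{1j})$ lie in $M$
and approximate $\theta(e_{ij})$.
Together they generate a finite dimensional algebra.
Now apply Lemma \ref{proj} (3) and the diagonal argument.
\end{proof}

The plan of the next proof, namely separating the colors by
central elements and then summing a geometric series,
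is due to W. Winter \cite{W}; see also \cite{V}.
We cannot add the quasitraces of non-commuting elements,
so we obtain the separating elements from estimates of ranks.

\begin{lem}\label{nucdim}
If $C$ has finite nuclear dimension,
then every unital homomorphism $C\to M$ is McDuff.
\end{lem}
\begin{proof}
Let the nuclear dimension be $m-1$, and
put $K=4m^2$ and $\gamma=K^{-m}/(2m)$.
Let $\alpha:C\to M$ be a non-zero homomorphism, not necessarily unital.
Put $e=\alpha(1)$ and $N=eMe\cap\alpha(C)'$.
We will find a homomorphism $\iota:Q\to N$ with
\begin{equation}\label{piece}
\sigma(\iota(1))\geq\gamma\sigma(e)\quad\forall\sigma\in X.
\end{equation}
This suffices.
Indeed, starting from a unital $\alpha$,
we repeat the construction with $(e-\iota(1))\alpha(\cdot)$, and so on.
We obtain homomorphisms $\iota_n:Q\to M\cap\alpha(C)'$ with orthogonal ranges
such that $\sigma(1-\sum_{k\leq n}\iota_k(1))\leq(1-\gamma)^n$.
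Their sum converges in $\|\cdot\|_2$ to a unital homomorphism.

Call a positive contraction $h\in N$ \emph{good}
if $h\alpha(C)$ commutes with a unital copy of $Q$ in $M$.

\emph{Step 1. If $h$ is good and $0<\delta\leq1$, then there is
a homomorphism $\iota:Q\to N$ such that $p=\iota(1)$ satisfies
$p\geq h-\delta e$ and $\hat p\geq\hat h$.}

Write the given copy of $Q$ as $Q\otimes Q$,
with $\ell$ in the first factor.
For $y\in Q\otimes Q$ and $c\in C$ we have $hy=yh\in eMe$ and
\[
hy\alpha(c)=yh\alpha(c)=h\alpha(c)y=\alpha(c)hy.
\]
So $hy\in N$.
Hence $f(h,\ell)y\in N$ for every continuous $f$ with $f(0,\cdot)=0$.
Under $\sigma\in X$, the joint distribution of $h$ and $\ell$ is
the product of $\mu_{\sigma,h}$ and Lebesgue measure.
By Remark \ref{Borel}, $p=1_{(0,\infty)}(h-\delta\ell)$ exists,
and it is a bounded $\|\cdot\|_2$-limit of such elements $f(h,\ell)$.
Thus $\iota(y)=p(1\otimes y)$ is a homomorphism into $N$.
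We have $p\geq h-\delta\ell\geq h-\delta$, and we may compress this by $e$.
Finally, $\sigma(p)=\int\min(s/\delta,1)\,d\mu_{\sigma,h}(s)\geq\sigma(h)$.

\emph{Step 2. There are homomorphisms $\iota_1,\dots,\iota_m:Q\to N$
with $\sum_j\iota_j(1)\geq e/2$.}

For $1\leq j\leq m$ and $k\in\N$ choose finite dimensional algebras $E_{j,k}$,
completely positive contractions $\eta_{j,k}:C\to E_{j,k}$ and
order zero maps $\theta_{j,k}:E_{j,k}\to C$ such that
$\sum_j\theta_{j,k}\eta_{j,k}(c)\to c$ for all $c\in C$.
Put $c_{j,k}=\theta_{j,k}\eta_{j,k}(1)$.
For each $j$, the map $(\theta_{j,k}\eta_{j,k})_k:C\to C_\infty$ is dominated,
in the completely positive order, by the inclusion.
By Arveson's Radon--Nikodym theorem \cite[Theorem 1.4.2]{Arv},
applied in a faithful representation of $C_\infty$,
it is multiplication by an operator commuting with $C$.
That operator is its value at $1$. So
\begin{equation}\label{RN}
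\|\theta_{j,k}\eta_{j,k}(c)-c_{j,k}c\|\to0,\qquad\|[c_{j,k},c]\|\to0
\quad\forall c\in C.
\end{equation}
Apply Lemma \ref{oz} to $\alpha\circ\theta_{j,k}$.
The diagonal argument, with the approximate solutions $\alpha(c_{j,k})$,
gives good elements $h_1,\dots,h_m$ with sum $e$.
Use Step 1 with $\delta=1/(2m)$.

\emph{Step 3. There are orthogonal positive contractions $b_1,\dots,b_m\in N$
with $\rho(b_i)\geq\gamma$ for all $\rho\in QT(N)$.}

Choose $y\in Q_+$ with spectrum $\{0,K,\dots,K^m\}$ such that
$\mu_{\tr,y}([K^i,\infty))=K^{-i}$ for $1\leq i\leq m$.
Put $s=\sum_j\iota_j(y)$, and let $\rho\in QT(N)$.
As $\sum_j\iota_j(1)$ is invertible in $N$ and $d_\rho$ is subadditive,
$\rho(\iota_j(1))\geq1/m$ for some $j$.
For self-adjoint elements, $a\leq a'$ implies $a_+\precsim a'_+$.
We apply this to $\iota_j(y)-K^ie/2\leq s-K^ie/2$ and
to $s-mK^ie\leq\sum_j(\iota_j(y)-K^ie)_+$, and get
\[
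\mu_{\rho,s}((K^i/2,\infty))\geq\frac{K^{-i}}m,\qquad
\mu_{\rho,s}((mK^i,\infty))\leq mK^{-i-1}=\frac{K^{-i}}{4m}.
\]
So each of the disjoint intervals $[K^i/2,mK^i]$ has measure at least $\gamma$.
Take $b_i=f_i(s)$, where the $f_i$ are continuous $[0,1]$-valued functions
with disjoint supports which equal $1$ on these intervals.

\emph{Step 4. Proof of \eqref{piece}.}

For $\sigma\in X$ and $c\in C_+$,
the map $x\mapsto\sigma(x\alpha(c))$ is a quasitrace on $N$,
because $\alpha(c)$ commutes with $N$.
Hence $\sigma(b_j\alpha(c))\geq\gamma\sigma(\alpha(c))$ by Step 3.
Put $h^{(k)}=\sum_jb_j\alpha(c_{j,k})$.
The summands are orthogonal and $\sigma\circ\alpha$ is linear, so
\[
\sigma(h^{(k)})\geq\gamma\,\sigma\Bigl(\alpha\Bigl(\sum_jc_{j,k}\Bigr)\Bigr),
\]
and the right-hand side tends to $\gamma\sigma(e)$ uniformly on $X$.
By \eqref{RN}, $h^{(k)}$ asymptotically commutes with each $\alpha(c)$,
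and $h^{(k)}\alpha(c)$ approaches the range of the order zero map
\[
\bigoplus_jE_{j,k}\ni(x_j)_j\longmapsto\sum_jb_j\alpha(\theta_{j,k}(x_j)).
\]
Lemma \ref{oz} and the diagonal argument give
a good $h$ with $\hat h\geq\gamma\hat e$.
Step 1 now yields \eqref{piece}.
\end{proof}

\begin{prop}\label{auto}
Under any of the conditions (a), (b), (c) of the introduction,
every unital homomorphism $\phi:C\to A$ is McDuff.
\end{prop}
\begin{proof}
(a) As $\cZ\cong\cZ^{\otimes\infty}$, there is a unital homomorphism
$\cZ\to A_\infty\cap\phi(C)'$.
Its composition with $q$ preserves $\|\cdot\|_2$,
since $\cZ$ has a unique quasitrace.
By completeness it extends to the tracial von Neumann closure of $\cZ$.
This is a $\mathrm{II}_1$ factor, so it contains $Q$ unitally.

(b) Let $\tau_1,\dots,\tau_m$ be the extreme points and
put $\rho=m^{-1}\sum_j\tau_j\circ\phi$.
Then $\|\phi(c)\|_2^2\leq m\|c\|_{2,\rho}^2$.
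Use \eqref{hyp}, Lemma \ref{oz} and the diagonal argument.

(c) Adjoining the unit to a subalgebra preserves
finite nuclear dimension \cite{WZ2}, and $\|\phi(c)\|_2\leq\|c\|_2$.
Use Lemma \ref{nucdim} and the diagonal argument.
\end{proof}

Suppose that $T(C)\neq\emptyset$.
Put $D=C\otimes Q$ and identify $T(D)$ with $T(C)$.
Let $\bar D$ be the uniform tracial completion \cite{Oz},
that is, the $C^*$-algebra of bounded $\|\cdot\|_2$-Cauchy sequences in $D$
modulo null sequences.
Each $\rho\in T(C)$ extends to $\bar D$,
and $\rho\mapsto\rho(x)$ is continuous and affine for $x\in\bar D$.
We compute $\|\cdot\|_2$ on $\bar D$ with these traces.
The unit ball is then complete.
The next lemma is a special case of the hyperfiniteness theorem of \cite{TC}.
We include a short proof.

\begin{lem}\label{AFD}
Any finitely many contractions in $D$ can be approximated in $\|\cdot\|_2$
by contractions in a unital finite dimensional subalgebra of $\bar D$.
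\end{lem}
\begin{proof}
After replacing $C$ by some $C\otimes M_n$,
we may assume that the finite set $F$ lies in $C$.
Write $D=C\otimes Q\otimes Q$, and let $\ep>0$.
For each choice of $E$, $\theta$ and $(x_c)_c$,
the left-hand side of \eqref{hyp} is a continuous affine function of $\rho$.
At every $\rho$ one of these functions is less than $\ep$.
By the Hahn--Banach theorem, a convex combination of them
is less than $\ep$ on all of $T(C)$.
We may take the weights to be rational.
Let $\theta_j$ be the maps which occur, and
let $p_j\in Q$ be projections with sum $1$ whose traces are the weights.
Then $\theta=\bigoplus_j\theta_j(\cdot)\otimes p_j\otimes1$ is
an order zero map from a finite dimensional algebra $E$ to $D$,
and $\|c-\theta(x_c)\|_2^2<\ep$ for suitable contractions $x_c\in E$.

Write $\theta=h\pi(\cdot)$ with $h=\theta(1)$,
and place $\ell$ in the last tensor factor.
For $m\in\N$ the distribution of $mh+\ell$ has no atoms under any trace.
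If $1\leq k\leq m$ and $g\in C_c((k,k+1))$,
then $g(ms+t)$ vanishes for small $s$ and all $t\in[0,1]$.
So $g(mh+\ell)\pi(x)\in D$ for $x\in E$.
Letting $g$ increase to $1$ as in Remark \ref{Borel},
we obtain homomorphisms
\[
\pi_k:E\to\bar D,\qquad\pi_k(x)=1_{(k,k+1)}(mh+\ell)\pi(x),
\]
with orthogonal ranges.
Since $|\lfloor ms+t\rfloor-ms|\leq1$ for $s,t\in[0,1]$, we have
$\|\theta(x)-\sum_k(k/m)\pi_k(x)\|_2\leq\|x\|/m$.
The algebra generated by $1$ and the $\pi_k(E)$ is as required.
\end{proof}

\begin{prop}\label{classM}
\begin{enumerate}
\item McDuff homomorphisms $\alpha,\beta:C\to M$ with
$\sigma\circ\alpha=\sigma\circ\beta$ for all $\sigma\in X$
are unitarily equivalent.
\item For every continuous affine map $\lambda:QT(A)\to T(C)$
there is a McDuff homomorphism $\alpha:C\to M$ with
$\widehat{\alpha(c)}=\hat c\circ\lambda$ for all self-adjoint $c\in C$.
\end{enumerate}
\end{prop}
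\begin{proof}
(1) Using the commuting copies of $Q$, extend $\alpha$ and $\beta$ to $D$.
Each $\sigma\in X$ induces the same trace on $D$ through both extensions.
The extensions are $\|\cdot\|_2$-contractive,
so they extend further to $\bar D$, where they still agree on $X$.
By Lemma \ref{proj} (1), their restrictions to
any unital finite dimensional subalgebra are unitarily equivalent.
Apply Lemma \ref{AFD} and the diagonal argument.

(2) Let $E\subset\bar D$ be unital and finite dimensional.
Lemma \ref{proj} gives a unital homomorphism $\iota:E\to M$ such that
$\widehat{\iota(x)}$ is the function $\tau\mapsto\lambda(\tau)(x)$
for self-adjoint $x\in E$.
In particular $\|\iota(x)\|_2\leq\|x\|_2$.
Fix a countable dense $\mathbb{Q}(i)$-$*$-subalgebra of $D$ containing $1$.
Approximate finitely many of its contractions $x$ by contractions $x'\in E$,
using Lemma \ref{AFD}.
The elements $\iota(x')$ approximately satisfy
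the algebraic relations among the $x$, and the required conditions on traces.
The diagonal argument gives a unital homomorphism $D\to M$
with the prescribed traces.
Let $\alpha$ be its restriction to $C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lifts of homomorphisms}

We now pass from $M$ to $A_\infty$, following \cite{Sch,CGSTW}.
In this section $C$ is unital, separable and nuclear, and satisfies the UCT.
We call a unital homomorphism $\alpha:C\to M$ \emph{uniformly faithful}
if $\inf_{\sigma\in X}\sigma(\alpha(c))>0$ for every non-zero $c\in C_+$.

\begin{lem}\label{sep}
Let $\alpha:C\to M$ be uniformly faithful.
Every separable subset of $M_2(A_\infty)$ lies in
a separable unital subalgebra $E$ with the following properties.
\begin{enumerate}
\item The ideal $I=E\cap M_2(J)$ is stable, and $\Cu(I)$ is almost unperforated.
\item The map $\alpha\oplus0$ is a large homomorphism into $E/I$,
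and every homomorphism $C\to E$ which lifts it is large.
\end{enumerate}
\end{lem}
\begin{proof}
We first note three properties of the ambient algebras.

Let $a=(a_n)_n\in M_2(J)_+$ and $\ep>0$.
Uniformly in $\tau$, we have $d_\tau((a_n-\ep/2)_+)\to0$ and
$d_\tau((\ep-a_n)_+)\to2$.
By \eqref{comp} there is $x\in M_2(J)$ with $x^*x=(a-\ep)_+$ and $x^2=0$.

Next, let $a,b$ be positive matrices over $J$ with $(m+1)[a]\leq m[b]$,
and let $\ep>0$.
There is $\delta>0$ such that
$(m+1)[(a_n-\ep)_+]\leq m[(b_n-\delta)_+]$ for large $n$.
So we find $x_n$ with $x_n^*x_n=(a_n-2\ep)_+$ and
$x_nx_n^*\in\her((b_n-\delta)_+)$.
The sequence $x=(x_n)_n$ is bounded, and $xx^*\in\her(b)$.
Thus $\Cu(J)$ is almost unperforated.

Finally, let $b$ be a non-zero positive element of
$\alpha(C)\oplus\C\subset M_2(M)$.
There are positive contractions $b',c'\in\her(b)$ with $c'b'=b'$ and
$\inf_\sigma\sigma(b')>0$.
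Lemma \ref{compM}, applied to $p=1_2$ and
direct sums of many copies of $b'$ and $c'$, shows that $b$ is full.

Choose a countable set of non-zero positive elements of $\alpha(C)\oplus\C$
meeting every non-zero ideal of that algebra.
Choose a separable unital $E_1$, containing the given set,
such that $q(E_1)$ contains $\alpha(C)\oplus\C$ and
the chosen elements are full in $q(E_1)$.
Given $E_k$, take a countable dense set of positive matrices over
$E_k\cap M_2(J)$, closed under rational cut-downs.
Obtain $E_{k+1}$ by adjoining the square-zero elements found above
and witnesses for all Cuntz subequivalences in $J$ between members of this set.
Let $E$ be the closure of the union.
Then $I$ is stable by \cite[Theorem 2.1 and Proposition 2.2]{HR},
and $\Cu(I)\to\Cu(J)$ is an order embedding.
This proves (1), and $\alpha\oplus0$ is large by construction.
If an element of $E$ has full image in $E/I$ and generates the ideal $I'$,
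then $E/I'$ is a unital quotient of the stable algebra $I$, and hence is zero.
So lifts are large as well.
\end{proof}

For such $E$, the canonical maps $E\to\cM(I)$ and $E/I\to\cM(I)/I$ are unital,
so they preserve largeness.
Also, $E$ is the pullback of $\cM(I)$ and $E/I$ over $\cM(I)/I$.
Therefore Theorem \ref{KK} applies to the lifts of $\alpha\oplus0$ to $E$.

\begin{lem}\label{lift}
Let $\alpha:C\to M$ be uniformly faithful.
\begin{enumerate}
\item Unital lifts $\Phi,\Psi:C\to A_\infty$ of $\alpha$
with $[\Psi,\Phi]=0$ in $KL(C,J)$ are unitarily equivalent.
\item If $\Phi$ is a unital lift and $x\in KL(C,J)$ satisfies $x([1])=0$,
then there is a unital lift $\Psi$ with $[\Psi,\Phi]=x$ in $KL(C,J)$.
\item If $\kappa\in KL(C,A_\infty)$ satisfies $\kappa([1])=[1]$ and
$K_0(q)\circ K_0(\kappa)=K_0(\alpha)$,
then there is a unital lift $\Phi$ with $KL(\Phi)=\kappa$.
\end{enumerate}
\end{lem}
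\begin{proof}
(1) As $\uK(C)$ is countable, we can choose $E$ in Lemma \ref{sep} so that
$[\Psi\oplus0,\Phi\oplus0]$ is defined and vanishes in $KL(C,I)$.
Theorem \ref{KK} (4) gives unitaries
which approximately conjugate $\Phi\oplus0$ to $\Psi\oplus0$.
They asymptotically commute with $1\oplus0$,
so their corners are close to unitaries of $A_\infty$.
The diagonal argument in $A_\infty$ gives a unitary equivalence.

For (2) and (3), it is enough to find a lift
$\Psi':C\to M_2(A_\infty)$ of $\alpha\oplus0$ with the required class.
Indeed, in both cases $[\Psi'(1)]=[1]$ in $K_0(A_\infty)$.
By \eqref{exact}, the pair of projections $\Psi'(1)$ and $1\oplus0$
has trivial class in $K_0(J)$.
Apply Lemma \ref{sep} and Theorem \ref{KK} (3) with $\C$ in place of $C$.
Close projections which agree modulo $J$ are conjugate in $1+M_2(J)$,
so we get a unitary $u\in1+M_2(J)$ with $u\Psi'(1)u^*=1\oplus0$.
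Then $\Ad u\circ\Psi'$ is a unital map into the corner $A_\infty$.

(2) Choose $E$ containing the range of $\Phi\oplus0$
so that $x$ comes from $KK(C,I)$.
Apply Theorem \ref{KK} (2).

(3) Lift $\kappa$ to $\tilde\kappa\in KK(C,A_\infty)$.
Every separable subalgebra of $M$ lies in a separable subalgebra $M'$ with
$K_1(M')=0$ and with $K_0(M')$ a divisible subgroup of $V$.
So the UCT gives $q_*\tilde\kappa=[\alpha]$ in $KK(C,M)$.
Choose $E$ so that $\tilde\kappa$ is defined over $E$
and this equality holds in $KK(C,E/I)$.
Since $C$ is nuclear, we have an exact sequence
\[
KK(C,I)\to KK(C,E)\to KK(C,E/I)\to\Ext(C,I).
\]
The last map sends $[\alpha\oplus0]$ to the class of the pulled back extension,
which is therefore zero.
By Theorem \ref{KK} (1), $\alpha\oplus0$ has a lift $\Phi_0:C\to E$.
By exactness $\tilde\kappa-[\Phi_0]$ comes from $KK(C,I)$.
Theorem \ref{KK} (2) gives a lift with class $\tilde\kappa$.
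\end{proof}

\begin{prop}\label{seq}
Let $\Phi:C\to A_\infty$ be McDuff, with $q\circ\Phi$ uniformly faithful.
\begin{enumerate}
\item Let $\Psi:C\to A_\infty$ be McDuff,
with $KL(\Psi)=KL(\Phi)$ and $\sigma\circ\Psi=\sigma\circ\Phi$
for all limit quasitraces $\sigma$.
Then $\Theta^\infty_{\Phi,\Psi}$ vanishes on $\Tor(K_1(C))$.
If $\Theta^\infty_{\Phi,\Psi}=0$, then $\Phi$ and $\Psi$ are unitarily equivalent.
\item For every homomorphism $\theta:K_1(C)\to V/V_0$
which vanishes on $\Tor(K_1(C))$,
there is a unital $\Psi$ with $q\circ\Psi=q\circ\Phi$,
$KL(\Psi)=KL(\Phi)$ and $\Theta^\infty_{\Phi,\Psi}=\theta$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $q\circ\Psi=q\circ\Phi$ and $K_1(\Psi)=K_1(\Phi)$.
Let $\xi$ be a path from $\Phi(u)$ to $\Psi(u)$.
Then $q\circ\xi$ is a loop.
By \eqref{limit} and Lemma \ref{det} (3),
its class in $K_0(M)=V$ is $\Delta_\infty(\xi)$.
The corresponding loop based at $1$ lifts to $t\mapsto\xi(t)\Phi(u)^*$.
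Hence
\begin{equation}\label{key}
[\Psi,\Phi]([u])=[\Psi(u)\Phi(u)^*]
=\partial\bigl(\Theta^\infty_{\Phi,\Psi}([u])\bigr).
\end{equation}
Recall from \eqref{exact} that $\partial$ is injective on $V/V_0$.

(1) By Proposition \ref{classM} (1),
$q\circ\Phi$ and $q\circ\Psi$ are unitarily equivalent.
The unitary lifts to $A_\infty$ by Lemma \ref{rr0},
so we may assume $q\circ\Psi=q\circ\Phi$.
The class $x=[\Psi,\Phi]\in KL(C,J)$ has trivial image in $KL(C,A_\infty)$.
By \eqref{exact} and \eqref{coeff}, all its components vanish
except possibly the one on $K_1(C)$, which is given by \eqref{key}.
Now $x$ commutes with the Bockstein maps $K_0(\,\cdot\,;\Z_n)\to K_1(\,\cdot\,)$,
whose ranges exhaust the torsion subgroup.
This proves the first assertion.
If $\Theta^\infty_{\Phi,\Psi}=0$, then $x=0$, and Lemma \ref{lift} (1) applies.

(2) Let $x:\uK(C)\to\uK(J)$ be $\partial\circ\theta$ on $K_1(C)$
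and zero on the other summands.
It kills torsion, and its range lies in the divisible group $\partial(V)$.
So it commutes with the Bockstein and coefficient maps.
Its image in $KL(C,A_\infty)$ is zero by \eqref{exact}.
Apply Lemma \ref{lift} (2) and \eqref{key}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Homomorphisms into pure $C^*$-algebras}

We can now prove the results announced in the introduction.

\begin{thm}\label{main}
Let $C$ be a unital separable nuclear $C^*$-algebra satisfying the UCT,
and let $A\in\cP$. Assume one of the following.
\begin{itemize}
\item[(a)] $A$ or $C$ is $\cZ$-stable.
\item[(b)] $QT(A)$ has finitely many extreme points.
\item[(c)] $C$ has tracially locally finite nuclear dimension.
\end{itemize}
For unital full homomorphisms $\phi,\psi:C\to A$, the following are equivalent.
\begin{enumerate}
\item There are unitaries $u_n\in A$ with
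$u_n\phi(c)u_n^*\to\psi(c)$ for all $c\in C$.
\item $KL(\phi)=KL(\psi)$, $\tau\circ\phi=\tau\circ\psi$ for all $\tau\in QT(A)$,
and $\bar\Theta_{\phi,\psi}=0$.
\end{enumerate}
\end{thm}
\begin{proof}
Condition (1) says that $\phi$ and $\psi$ are unitarily equivalent
as maps into $A_\infty$.
It implies that they agree on $\uK(C)$ and on quasitraces,
and that $\bar\Theta_{\phi,\psi}=\Theta^\infty_{\phi,\psi}=0$.

Conversely, assume (2).
Both maps are McDuff by Proposition \ref{auto}.
If $c\in C_+$ is non-zero, then $\phi(c)$ is full,
so $\tau(\phi(c))>0$ for every $\tau$ in the compact set $QT(A)$.
Thus $q\circ\phi$ is uniformly faithful,
and Proposition \ref{seq} (1) gives (1).
\end{proof}

\begin{cor}\label{simple}
Let $A$ be a unital simple stably finite $C^*$-algebra.
Conditions (1) and (2) above are equivalent
for unital monomorphisms $\phi,\psi:C\to A$ in each of the following cases.
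\begin{itemize}
\item[(i)] $A$ is $\cZ$-stable, and
$C$ is any unital separable nuclear $C^*$-algebra satisfying the UCT.
\item[(ii)] $A$ is pure, and $C=C(Y)$ for a compact metrizable space $Y$,
or $C$ is any unital separable AH or ASH algebra.
\end{itemize}
\end{cor}

The targets in \cite{M} are simple, stably finite and $\cZ$-stable,
and their quasitraces are traces.
So case (i) contains the three main results of that paper.
The next theorem determines the range of the invariant.

\begin{thm}\label{range}
Let $C$ be a unital separable nuclear $C^*$-algebra satisfying the UCT,
and let $A\in\cP$.
\begin{enumerate}
\item Let $\kappa\in KL(C,A)$ satisfy $\kappa([1])=[1]$.
Let $\lambda:QT(A)\to T(C)$ be a continuous affine map
whose values are faithful traces, and
suppose that $D_A(\kappa(x))=D_C(x)\circ\lambda$ for all $x\in K_0(C)$.
Then there is a unital full McDuff homomorphism $\phi:C\to A$ with
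$KL(\phi)=\kappa$ and $\tau\circ\phi=\lambda(\tau)$ for all $\tau\in QT(A)$.
\item Given any such $\phi$ and any homomorphism
$\theta:K_1(C)\to\Aff(QT(A))/\overline{\Ima D_A}$ which vanishes on torsion,
there is another such homomorphism $\psi$
with $\bar\Theta_{\phi,\psi}=\theta$.
\end{enumerate}
\end{thm}
\begin{proof}
Call $\Phi:C\to A_\infty$ \emph{admissible} if it is McDuff,
$KL(\Phi)$ is the image of $\kappa$, and
$\widehat{\Phi(c)}=\hat c\circ\lambda$ for self-adjoint $c$.
The last condition makes $q\circ\Phi$ uniformly faithful.
Admissible maps exist by Proposition \ref{classM} (2) and Lemma \ref{lift} (3).

A map $r:\N\to\N$ with $r(n)\to\infty$ acts on $A_\infty$, $M$ and $V/V_0$
by $r^*((x_n)_n)=(x_{r(n)})_n$, and this action preserves admissibility.
By \cite[Theorem 4.3]{G20} and the diagonal argument,
$\Phi$ is unitarily equivalent to a homomorphism into $A$
if it is unitarily equivalent to every $r^*\circ\Phi$.
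Note also that the elements of $V/V_0$ fixed by all $r^*$ are those of $G$.
Indeed, by Lemma \ref{V0}, a representing sequence of a fixed element
is Cauchy in the complete metric group $G$.

Let $\Phi$ be admissible and $[u]\in K_1(C)$.
After stabilizing $u$, choose a path $\xi$ over $A_\infty$
from a unitary over $A$ of class $\kappa([u])$ to $\Phi(u)$.
Let $\delta_\Phi([u])$ be the class of $\Delta_\infty(\xi)$ in $(V/V_0)/G$.
Loops have determinant in $V_0$.
Paths over $A$, and images under $\Phi$ of paths over $C$,
have constant determinant.
So $\delta_\Phi$ is a well-defined homomorphism.
The path $\bar\xi*(r^*\circ\xi)$ shows that
\[
\Theta^\infty_{\Phi,r^*\circ\Phi}([u])
=r^*\Delta_\infty(\xi)-\Delta_\infty(\xi)+V_0.
\]
Thus $\delta_\Phi([u])=0$ exactly when the left-hand side vanishes for all $r$.
By Proposition \ref{seq} (1), $\delta_\Phi$ vanishes on torsion,
and $\Phi$ is unitarily equivalent to a homomorphism $\phi:C\to A$
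if $\delta_\Phi=0$.
In that case $\phi$ is unital and McDuff and induces $\lambda$.
It is full because each $\lambda(\tau)$ is faithful.
Also $KL(\phi)=\kappa$, because $\uK(A)\to\uK(A_\infty)$ is injective.

For admissible $\Phi$ and $\Psi$ we have
$\delta_\Psi=\delta_\Phi+\Theta^\infty_{\Phi,\Psi}$ modulo $G$.
To prove (1), start with any admissible $\Phi$.
As $G$ is divisible, the quotient map $V/V_0\to(V/V_0)/G$ splits.
So $-\delta_\Phi$ lifts to a homomorphism into $V/V_0$ vanishing on torsion.
Proposition \ref{seq} (2) gives an admissible $\Psi$ with $\delta_\Psi=0$.
To prove (2), apply Proposition \ref{seq} (2) to $\phi$ and $\theta$.
Since $\delta_\phi=0$ and $\theta$ takes values in $G$,
we again have $\delta_\Psi=0$.
\end{proof}

Under the hypotheses of Theorem \ref{main}, it follows that
the approximate unitary equivalence classes
inducing a given pair $(\kappa,\lambda)$ form
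a principal homogeneous space over
\[
\Hom\bigl(K_1(C)/\Tor(K_1(C)),\ \Aff(QT(A))/\overline{\Ima D_A}\bigr).
\]

We finally show that $\Theta_{\phi,\psi}$ cannot be replaced
by the tracial determinant.
This is the only proof in which we use the preprint \cite{OAI}.
It provides a unital simple stably finite $C^*$-algebra $B$
such that $B\otimes C^*_r(\mathbb{F}_2)$ is properly infinite.
Such a $B$ has a normalized quasitrace $\tau$ but no tracial state.

\begin{prop}\label{example}
There are a unital simple stably finite $\cZ$-stable $C^*$-algebra $A$
without tracial states and
unital monomorphisms $\phi_s:C(\T)\to A$, $s\in\R$,
which agree on $KL$ and on all quasitraces,
but no two of which are approximately unitarily equivalent.
\end{prop}
\begin{proof}
Let $D$ be a unital simple Goodearl algebra over $[0,1]$
with two distinct tracial states $\rho_0,\rho_1$ \cite{Goo}.
Then $D\otimes Q$ is the closure of an increasing union of
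unital subalgebras $D_k\cong C([0,1],M_{n_k})$.
The algebra $A=B\otimes D\otimes Q$ is simple and $\cZ$-stable,
and has no tracial state.
Let $\mu_{j,k}$ be the measure on $[0,1]$
corresponding to $(\rho_j\otimes\tr)|_{D_k}$.
Define quasitraces on $B\otimes D_k=C([0,1],M_{n_k}(B))$ by
\[
\tau_{j,k}(f)=\frac1{n_k}\int_0^1\tau(f(t))\,d\mu_{j,k}(t).
\]
The algebra $A$ embeds in $\prod_k(B\otimes D_k)/\bigoplus_k(B\otimes D_k)$.
Taking limits along a fixed free ultrafilter,
we get $\tau_j\in QT(A)$ extending $\rho_j$ for $j=0,1$.
In particular $A$ is stably finite.
If $p$ is a projection over $B\otimes D_k$, then $\tau(p(t))$ is constant in $t$.
So every function in $\overline{\Ima D_A}$
takes the same value at $\tau_0$ and $\tau_1$.

Choose a self-adjoint $a\in D$ with $\rho_0(a)\neq\rho_1(a)$,
and let $\phi_s$ send the generator $z$ of $C(\T)$ to $\exp(2\pi i(sa+\ell))$.
Every element of $QT(A)$ restricts to a product trace on $D\otimes Q$,
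and so induces Haar measure on $\T$.
The maps $\phi_s$ are therefore injective and agree on quasitraces.
They are homotopic, so they agree on $KL$.
For the path $t\mapsto\phi_{s+t(s'-s)}(z)$,
the logarithms $sa+\ell$ and $s'a+\ell$
make the loop in \eqref{formula} null-homotopic.
Hence $\Theta_{\phi_s,\phi_{s'}}([z])=(s'-s)\hat a+\Ima D_A$.
For $s\neq s'$ this function separates $\tau_0$ from $\tau_1$,
so $\bar\Theta_{\phi_s,\phi_{s'}}\neq0$.
Theorem \ref{main} completes the proof.
\end{proof}

\begin{rem}\label{open}
Conditions (a), (b), (c) enter Theorem \ref{main}
only through Proposition \ref{auto}.
So for every $A\in\cP$ and every unital separable nuclear UCT algebra $C$,
our invariant classifies the unital full McDuff homomorphisms $C\to A$.
We do not know whether a unital homomorphism from a separable nuclear algebra
to an algebra in $\cP$ can fail to be McDuff.
\end{rem}

\end{document}
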